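\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\p{\mathfrak{p}}
\def\ro{\mathfrak{o}}
\def\F{\mathcal{F}}
\def\W{\mathcal{W}}

\begin{document}

\title[Non-vanishing of Rankin-Selberg Convolutions]{Non-vanishing of Central Values of Rankin-Selberg Convolutions: The Case $\GL(2m+2)\times\GL(m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $m\geq2$, and let $\pi$ be any cuspidal automorphic representation of $\GL(2m+2)$ over any number field. We show that the completed Rankin-Selberg $L$-function $\Lambda(s,\pi\times\tau)$ is non-zero at $s=\frac12$ for infinitely many cuspidal representations $\tau$ of $\GL(m)$ with a prescribed central character. The same holds at any other given point $s$. This is an analogue in every rank of the theorem of Radziwi\l\l\ and Yang \cite{RY} for $\GL(4)\times\GL(1)$. The proof uses an exact summation formula over the level, which exchanges principal series and supercuspidal data at one finite place.
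\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The central values of the twists of an automorphic $L$-function are expected to remember the underlying form. Luo and Ramakrishnan \cite{LR} proved this for character twists of a holomorphic newform. Ganguly, Hoffstein, and Sengupta \cite{GHS} did so for convolutions with forms of large weight, and Hamieh and Tanabe \cite{HT} extended their theorem to Hilbert modular forms. Each of these proofs evaluates a first moment, and so shows along the way that the central values are not all zero. For a general cuspidal representation $\pi$ of $\GL(n)$, even this is a well-known problem: for how small an $m$ is there a cuspidal $\tau$ on $\GL(m)$ with $L(\frac12,\pi\times\tau)\neq0$? The central character of $\tau$ must be normalized here, since otherwise a twist by $|\det|^{it}$ settles the matter trivially.

For $m=1$, the case $n=2$ is due to Rohrlich \cite{Roh}. Over $\Q$, the case $n=3$ is due to Luo \cite{Luo}, and the case $n=4$ to Radziwi\l\l\ and Yang \cite{RY}, who describe it as the limit of analytic methods. Blomer, Li, and Miller \cite{BLM} treated $(n,m)=(4,2)$ for self-dual $\pi$ of level one over $\Q$. In higher rank, period integrals give results when $m$ is close to $n$; see for instance Jana-Nunes \cite{JN} and Yang \cite{Yang}. There are also $p$-adic methods for certain cohomological $\pi$ \cite{DJR}. We know of no result in the literature which applies to an arbitrary $\pi$ with $n\geq5$ and $m<n/2$. We prove the following theorem, in the notation of Section~\ref{sec:background}.

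\begin{thm}\label{thm:main}
Let $F$ be a number field, let $m\geq2$, and let $\pi$ be a unitary cuspidal automorphic representation of $\GL_{2m+2}(\A_F)$. Let $\omega$ be a unitary Hecke character of $F$, and let $s\in\C$. Then there are infinitely many cuspidal automorphic representations $\tau$ of $\GL_m(\A_F)$ with central character $\omega$ such that
\[\Lambda(s,\pi\times\tau)\neq0.\]
More precisely, there is a set of finite places of positive density, depending only on $F$ and $m$, such that for each $v$ in this set one can take $\tau$ to be supercuspidal at $v$.
\end{thm}

The first cases are $\GL(6)\times{\rm PGL}(2)$ and $\GL(8)\times{\rm PGL}(3)$. Nothing is assumed about the self-duality, the ramification, or the archimedean type of $\pi$. If $\pi$ is tempered at infinity, then the gamma factor of $\pi\times\tau$ has no pole on $\Re(s)=\frac12$, so the finite part $L(\frac12,\pi\times\tau)$ is non-zero as well. The theorem falls short of the full problem in two ways. It does not reach twists of bounded rank, and it does not show that these values determine $\pi$.

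We do not evaluate a moment asymptotically. The first moment of $\Lambda(s,\pi\times\tau)$ is a linear form $M$ on $\pi$, and it has a cuspidal part and an Eisenstein part. The Eisenstein part is non-zero, because for $m\geq2$ it has a continuous parameter. The task is to transfer this to the cuspidal part. To do so, we show that a sum of translates of $M$, over a variable $q\in F^\times$ which plays the role of the level, is the constant term of an automorphic function on an auxiliary group $\SL_2$. The function comes from the Fourier coefficient of $\pi$ attached to the partition $(m,m,1,1)$, which is where $n=2m+2$ is used. Its constant term has a functional equation. We apply this to vectors at one place $v$ which are indexed by $2\times2$ matrix polynomials $T$. The spectrum that such a vector sees is governed by a polynomial $P_T$ of degree $m$, and the functional equation replaces $T$ by a conjugate $T^*$. It remains to find $T$ with $P_T$ split and $P_{T^*}$ irreducible.

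Several ingredients come from earlier work. The idea that a reciprocity formula and a non-zero Eisenstein term force cuspidal non-vanishing is from \cite{BLM}, where it takes a quantitative form. The exchange of roots is that of Ginzburg-Rallis-Soudry \cite[Section~7.1]{GRS}; see also \cite{GGS}. Our integral over a diagonal $\GL_2$ is modelled on that of Ginzburg-Rallis \cite{GR}. The local vectors go back to Howe, Rodier \cite{Rod}, and M\oe glin-Waldspurger \cite{MW1}, and we use them in the spirit of Nelson-Venkatesh \cite{NV} and Marshall \cite{Mar}. The search for an extra $\SL_2$ at $n=2m+2$ was suggested by an analogy with symmetry enhancement in five-dimensional gauge theory \cite{Yon}, which plays no part in the proofs.

\medskip

Section~\ref{sec:background} collects notation and standard facts. In Section~\ref{sec:proof}, we define $M$ and deduce the theorem from Lemma~\ref{lem:main} and Proposition~\ref{prop:T}. The three statements of the lemma are proved in Sections~\ref{sec:level}, \ref{sec:cusp}, and \ref{sec:eis}, and the proposition is proved in Section~\ref{sec:T}.

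\section{Notations and Preliminaries}\label{sec:background}

\subsection{The Base Field}
Let $\A$ be the ring of ad\`eles of $F$. For an algebraic group $G$ we put $[G]=G(F)\backslash G(\A)$, which has volume one if $G$ is unipotent. Throughout, $v$ is a finite place, $\ro$ is the ring of integers of $F_v$, and $\p$ is its maximal ideal. A superscript $v$ indicates that this place is omitted.

We also have an integer $N\geq1$ and a non-trivial character $\psi$ of $\A/F$ such that $\psi_v$ is trivial on $\p^{2N}$ but not on $\p^{2N-1}$. Given $v$ and $N$, such a $\psi$ is obtained by rescaling any non-trivial character by an element of $F^\times$. Thus $\p^N$ is its own dual lattice with respect to $\psi_v$.

\subsection{Cusp Forms and Their Fourier Coefficients}
Put $n=2m+2$. We name the indices $1,\dots,n$, in this order,
\[a_1,\dots,a_m,\;x,\;b_1,\dots,b_m,\;y,\]
and we also write $b_0=x$ and $b_{m+1}=y$. We group them into the blocks
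\[V_i=\{a_i,b_i\}\quad(1\leq i\leq m),\qquad V_0=\{x,y\}.\]
The following subgroups of $\GL_n$ will be used:
\begin{itemize}
\item $\GL_m$, acting on the indices $a_1,\dots,a_m$, and its center $Z$;
\item $H=\GL_2$, acting diagonally on $V_1,\dots,V_m$;
\item $H'=\SL_2$, acting on $V_0$.
\end{itemize}
Note that $Z=\{\diag(z,1)\}\subset H$. We write $N_k$ for the upper unipotent subgroup of $\GL_k$ and $E_{jk}$ for the matrix units, and we put
\[e=\sum_{i=1}^{m-1}(E_{a_{i+1}a_i}+E_{b_{i+1}b_i}),\qquad e_0=e+E_{b_1x}+E_{yb_m}.\]

We identify $\pi=\pi_v\otimes\pi^v$ with its space of smooth cusp forms, and we write $g\varphi$ for the right translate of $\varphi$. The rapid decay of cusp forms will be used in the following standard form. Fix any total order of the indices, and let $g=u\diag(r_1,\dots,r_n)k$ be an Iwasawa decomposition for that order. Then, for all $j$ and all $A\geq0$,
\begin{equation}\label{eqn:decay}
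\varphi(g)\ll_{\varphi,A}\left(|r_1\cdots r_j|\,|r_1\cdots r_n|^{-j/n}\right)^{-A}.
\end{equation}

A strict partial order on the indices defines a unipotent group $U=1+\mathfrak u$, where $\mathfrak u$ is spanned by the $E_{jk}$ with $j<k$. If $\epsilon\in M_n(F)$ satisfies $\tr(\epsilon\mathfrak u^2)=0$, then $u\mapsto\psi(\tr\epsilon(u-1))$ is a character of $[U]$, and we set
\[\F_{U,\epsilon}(\varphi)=\int_{[U]}\varphi(u)\,\psi\left(-\tr\epsilon(u-1)\right)du.\]

Let $K=1+\p^NM_n(\ro)$. Each $\xi\in M_n(\ro)$ defines a character $\chi_\xi(k)=\psi_v(\tr\xi(k-1))$ of $K$, which depends only on $\xi$ modulo $\p^N$. We denote by $\pi_v[\xi]$ the $\chi_\xi$-eigenspace of $K$ in $\pi_v$. We use the same notation for $\GL_m$ and $K_m=K\cap\GL_m(F_v)$. For $g\in\GL_n(\ro)$, we have $g\,\pi_v[\xi]=\pi_v[g\xi g^{-1}]$.

We say that $\xi$ is \emph{adapted} to $(U,\epsilon)$ if $\xi_{kj}=\epsilon_{kj}$ whenever $j<k$. We say that $\xi$ is \emph{null} for a linear form on $\pi$ if that form vanishes on $\pi_v[\xi]\otimes\pi^v$. If the form transforms by a scalar under $g\in\GL_n(\ro)$, then $\xi$ is null if and only if $g\xi g^{-1}$ is null.

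Next we recall the exchange of roots. Let $C=1+\mathfrak c$ and $X_i=1+\mathfrak x_i$, for $i=1,2$, be groups as above, and put $\mathfrak d=\mathfrak c\oplus\mathfrak x_1\oplus\mathfrak x_2$. Let $\epsilon\in M_n(\Z)$. Suppose that
\[\mathfrak x_i^2=0,\qquad \mathfrak d^2\subset\mathfrak c,\qquad \tr(\epsilon\mathfrak x_i)=\tr(\epsilon\mathfrak c\mathfrak d)=\tr(\epsilon\mathfrak d\mathfrak c)=0,\]
and that the pairing $\langle u_1,u_2\rangle=\tr\epsilon(u_1u_2-u_2u_1)$ on $X_1\times X_2$ is unimodular over $\Z$. We then say that $CX_1$ and $CX_2$ differ by an \emph{exchange}. Let $R$ be a subgroup of $\GL_n$ which normalizes $\mathfrak c,\mathfrak x_1,\mathfrak x_2$ and commutes with $\epsilon$, and let $\Delta$ be its modulus on $X_1(\A)$.

\begin{lemma}\label{lem:exchange}
For each $\varphi\in\pi$ there is a $\varphi'\in\pi$, and for each $\varphi'\in\pi$ there is a $\varphi\in\pi$, such that
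\[\F_{CX_1,\epsilon}(g\varphi)=\Delta(g)\,\F_{CX_2,\epsilon}(g\varphi')\qquad\text{for all }g\in R(\A).\]
If $\xi$ is adapted to both $(CX_1,\epsilon)$ and $(CX_2,\epsilon)$, the same is true with $\pi_v[\xi]\otimes\pi^v$ in place of $\pi$.
\end{lemma}

\begin{proof}
We drop $\epsilon$ from the notation. Fourier expansion along $[X_2]$ gives
\[\F_C(\phi)=\sum_{u_1\in X_1(F)}\F_{CX_2}(u_1\phi).\]
Let $f$ be a Schwartz-Bruhat function on $X_2(\A)$, and put $\hat f(u_1)=\int f(u_2)\psi(\langle u_1,u_2\rangle)\,du_2$. Commuting $u_2$ past $u_1$ shows that
\[\F_{CX_2}\left(gu_1(f*\phi)\right)=\hat f(u_1)\,\F_{CX_2}(gu_1\phi).\]
We apply the expansion to the $X_1$-translates of $g(f*\phi)$, integrate over $[X_1]$, and unfold. This gives
\[\F_{CX_1}\left(g(f*\phi)\right)=\Delta(g)\int_{X_1(\A)}\F_{CX_2}\left(gu_1(f*\phi)\right)du_1=\Delta(g)\,\F_{CX_2}\big(g(\hat f*\phi)\big).\]
By the Dixmier-Malliavin theorem \cite{DM}, every smooth vector is a finite sum of vectors $f*\phi$, and also a finite sum of vectors $\hat f*\phi$. This proves the first statement.

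For the second, note that $\pi_v[\xi]$ is fixed by $X_1(\p^N)$ and $X_2(\p^N)$. Take $f_v$ to be the characteristic function of $X_2(\p^N)$. Then $\hat f_v$ is a positive multiple of the characteristic function of $X_1(\p^N)$. Both act on $\pi_v[\xi]$ by non-zero scalars, and we argue as before away from $v$.
\end{proof}

\subsection{Rankin-Selberg Convolutions}\label{sec:RS}
Let $Y$ be the group of the order $\{a_1,\dots,a_m,x\}<b_1<\dots<b_m<y$. The function $g\mapsto\F_{Y,e_0}(g\varphi)$ is rapidly decreasing on $[\GL_m]$, including in both directions of the center. This follows from (\ref{eqn:decay}) on placing $x$ either before or after all the $a_i$. For an automorphic form $f$ on $\GL_m(\A)$, the integral
\[I(s,\varphi,f)=\int_{[\GL_m]}\F_{Y,e_0}(g\varphi)f(g)|\det g|^{s-\frac{n-m}2}\,dg\]
is therefore entire in $s$. For $\Re(s)$ large, it unfolds to
\begin{equation}\label{eqn:RS}
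I(s,\varphi,f)=\int_{N_m(\A)\backslash\GL_m(\A)}W_\varphi(g)W'_f(g)|\det g|^{s-\frac{n-m}2}\,dg,
\end{equation}
where $W_\varphi$ and $W'_f$ are the Whittaker functions for $\psi$ and $\psi^{-1}$, respectively. The unramified local integrals are the local $L$-factors. If $\tau$ is cuspidal, then the completed $L$-function $\Lambda(s,\pi\times\tau)$ is entire, and every local integral is an entire multiple of the local $L$-factor. Hence
\begin{equation}\label{eqn:criterion}
I(s,\varphi,f)\neq0\text{ for some }\varphi\in\pi,\ f\in\tau\quad\Longrightarrow\quad\Lambda(s,\pi\times\tau)\neq0.
\end{equation}
For these facts, see \cite{JPSS}, \cite{J1}, and \cite{Cog}.

We also use the Kirillov model. At any place $w$, every smooth $\psi_w$-equivariant function on $\GL_{n-1}(F_w)$ with compact support modulo $N_{n-1}(F_w)$ is the restriction of a Whittaker function of $\pi_w$ (see \cite{BZ} and \cite{J2}). The same is then true with $m$ in place of $n-1$.

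\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{The First Moment}\label{sec:moment}
Fix $s$ and $\omega$, and put $\mu(z)=\omega(z)|z|^{m(s-\frac{n-m}2)}$. For $\varphi\in\pi$ and $g\in\GL_m(\A)$, define
\[\Theta_\varphi(g)=|\det g|^{s-\frac{n-m}2}\int_{[Z]}\F_{Y,e_0}(zg\varphi)\mu(z)\,dz.\]
This is a smooth automorphic function with central character $\omega^{-1}$, and it is rapidly decreasing modulo the center. If $f$ has central character $\omega$, then
\begin{equation}\label{eqn:pairing}
\int_{Z(\A)\GL_m(F)\backslash\GL_m(\A)}\Theta_\varphi(g)f(g)\,dg=I(s,\varphi,f).
\end{equation}
Let $\W(\Theta)$ denote the $\psi$-Whittaker coefficient, at the identity, of a function $\Theta$ on $[\GL_m]$. We set
\[M(\varphi)=\W(\Theta_\varphi)=\int_{[Z]}\F_{N_mY,e_0}(z\varphi)\mu(z)\,dz.\]
By (\ref{eqn:pairing}), the spectral expansion of $\Theta_\varphi$ writes $M(\varphi)$ as a weighted first moment of the values $\Lambda(s,\pi\times\tau)$.

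We now define the local data. Call $T=(T_{jk})\in M_2(\ro[t])$ \emph{admissible} if
\[T(t)=t^{m+1}-d\,t^m+(\text{lower terms}),\qquad d=\diag(\delta,-\delta),\qquad\det T(t)=t^n,\]
and if $2\delta$, $T_{21}(\delta)$, and $T_{12}(-\delta)$ are units. For such a $T$, put
\[\lambda=\frac{T_{11}(\delta)}{T_{21}(\delta)},\qquad P_T=\frac{T_{11}-\lambda T_{21}}{t-\delta}.\]
This is a monic polynomial of degree $m$ with no term in $t^{m-1}$. We also put
\[\sigma=\begin{bmatrix}0&-(2\delta)^{-1}\\2\delta&0\end{bmatrix},\qquad
T^*=\sigma T\sigma^{-1}=\begin{bmatrix}T_{22}&-T_{21}/4\delta^2\\-4\delta^2T_{12}&T_{11}\end{bmatrix}.\]
The matrix $T^*$ is admissible, with $-\delta$ in place of $\delta$.

Divide $T$ on the right by $t-d$, and write
\[T(t)=A(t)(t-d)-c,\qquad A(t)=t^m+A_1t^{m-1}+\dots+A_m.\]
Then $A_1=0$. Let $\xi^0_T\in M_n(\ro)$ be the matrix with the $2\times2$ blocks
\begin{equation}\label{eqn:xi}
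\begin{gathered}
(\xi_T^0)_{V_1V_i}=-A_i\quad(1\leq i\leq m),\qquad(\xi_T^0)_{V_{i+1}V_i}=1\quad(1\leq i<m),\\
(\xi_T^0)_{V_1V_0}=c,\qquad(\xi_T^0)_{V_0V_m}=1,\qquad(\xi_T^0)_{V_0V_0}=d,
\end{gathered}
\end{equation}
and with all other blocks zero. Block elimination gives $\det(t-\xi^0_T)=\det T(t)=t^n$. The element $(\sigma,\sigma)$ of $H\times H'$ conjugates $\xi_T^0$ to $\xi^0_{T^*}$.

We make three further conjugations. Put $q_0=-T_{21}(\delta)$, so that the first column of $c$ is $q_0\,{}^t(\lambda,1)$. Put $\beta_0=(0,1)$ and $\gamma_0={}^t(0,1)$. Let $\iota(q)$ be the diagonal matrix with $q$ at the index $x$ and $1$ elsewhere.
\begin{itemize}
\item Conjugating $\xi_T^0$ by $\left[\begin{smallmatrix}1&-\lambda\\0&1\end{smallmatrix}\right]\in H(\ro)$ gives a matrix $\xi_T^1$ with $(\xi_T^1)_{V_1x}=q_0\gamma_0$ and $(\xi_T^1)_{yV_m}=\beta_0$.
\item Conjugating $\xi_T^1$ by $\iota(q_0)$ gives a matrix $\xi_T^2$ with $(\xi^2_T)_{V_1x}=\gamma_0$.
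\item Conjugating $\xi_T^2$ by $u_T=1-\sum_i(A_i)_{21}E_{xa_i}$ clears the entries $(b_1,a_i)$ and otherwise changes only the row $x$. We call the result $\xi_T$.
\end{itemize}

We call a square matrix \emph{Hessenberg} if it has ones on the subdiagonal and zeros below it. The matrix $\xi_T$ has the following properties.
\begin{enumerate}
\item[(i)] Its block on $b_0,\dots,b_{m+1}$ is Hessenberg. Its entry $(b_j,a_i)$ is zero for $j\geq1$, and its entry $(a_i,b_j)$ is zero for $j<i$.
\item[(ii)] Its block $\zeta_T$ on $a_1,\dots,a_m$ is a Hessenberg companion matrix, with the coefficients in the first row. The characteristic polynomial of $\zeta_T$ is $A_{11}(t)-\lambda A_{21}(t)=P_T$.
\item[(iii)] Identify a row $(r_1,\dots,r_m)$ with $\sum r_it^{m-i}$ in $\ro[t]/(P_T)$, so that right multiplication by $\zeta_T$ is multiplication by $t$. Then the row $\rho_T=((\xi_T)_{xa_i})_i$ corresponds to $q_0-(t-\delta)A_{21}(t)=-T_{21}$.
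\end{enumerate}

\subsection{Proof of Main Theorem}\label{sec:mainproof}
Fix a character $\psi_0$ of $F_v$ of conductor $\ro$, and a $\psi_0$-Whittaker function $W_0$ of $\pi_v$ with $W_0(1)=1$. From now on, $N$ is so large that $K$ fixes $W_0$ and $\omega_v$ is trivial on $1+\p^N$.

\begin{lemma}\label{lem:main}
Let $T$ be admissible.
\begin{enumerate}
\item If $\xi_{T^*}$ is null for $M$, then $\xi_T$ is null for $M$.
\item If $P_T$ is irreducible modulo $\p$ and $\xi_T$ is not null for $M$, then $\Lambda(s,\pi\times\tau)\neq0$ for some cuspidal $\tau$ which has central character $\omega$ and is supercuspidal at $v$.
\item If $P_T$ has $m$ distinct non-zero roots in $\ro/\p$, then $\xi_T$ is not null for $M$.
\end{enumerate}
\end{lemma}

\begin{prop}\label{prop:T}
For all $v$ in a set of positive density, there is an admissible $T$ such that $P_T$ has $m$ distinct non-zero roots in $\ro/\p$ and $P_{T^*}$ is irreducible modulo $\p$.
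\end{prop}

The proofs occupy the remaining sections. Granting them, choose $v$ and $T$ as in the proposition, and then choose $N$ and $\psi$. By the third statement of the lemma, $\xi_T$ is not null for $M$. By the first, neither is $\xi_{T^*}$. The second statement, applied to $T^*$, gives a representation $\tau$ as required. A given $\tau$ is supercuspidal at only finitely many places, so varying $v$ gives infinitely many $\tau$. This proves Theorem~\ref{thm:main}.

\section{Summation over the Level}\label{sec:level}

\subsection{Five Fourier Coefficients}
We consider the groups defined by the following orders:
\begin{align*}
U_0&:\ V_1<\dots<V_{m-1}<V_m\cup V_0;\\
U_1&:\ \text{the order of $U_0$ together with $x<y$};\\
U_2&:\ V_1<\dots<V_m,\quad x<V_i\ (i\geq2),\quad V_i<y\ (1\leq i<m),\quad x<y;\\
U_3&:\ x<V_1<\dots<V_m<y;
\end{align*}
and we put $U_4=N_mY$. Write $\F_i=\F_{U_i,e}$ for $i=0,1,2$, and $\F_i=\F_{U_i,e_0}$ for $i=3,4$. We need three chains of exchanges.

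\medskip
(a) For $1\leq i\leq m$, take the order given by $V_1<\dots<V_m$, $V_j<y$ for $1\leq j<m$, and $x<y$, together with
\[V_j<x\quad(1\leq j<i),\qquad x<V_j\quad(j>i).\]
This gives $U_1$ for $i=m$ and $U_2$ for $i=1$. Passing from $i+1$ to $i$ exchanges the entries $(V_i,x)$ for the entries $(x,V_{i+1})$. Here $\epsilon=e$ and $R=H$, and the product of the moduli is $|\det h|^{m-1}$.

\medskip
(b) In the same way, exchanging $(V_i,V_0)$ for $(V_0,V_{i+1})$, for $i=m-1,\dots,1$, leads from $U_0$ to the group $U_0^-$ of the order $V_0\cup V_1<V_2<\dots<V_m$. Here $\epsilon=e$ and $R=H\times H'$, and the product of the moduli is $|\det h|^{2m-2}$.

\medskip
(c) For $0\leq k\leq m$, take the order given by $a_1<\dots<a_m$ and $b_0<\dots<b_{m+1}$, together with
\[b_j<a_i\quad(j<i-k),\qquad a_i<b_j\quad(j>i-k\text{ and }j\geq1).\]
This gives $U_3$ for $k=0$ and $U_4$ for $k=m$. Passing from $k$ to $k+1$ exchanges the entries $(b_{i-k-1},a_i)$ for the entries $(a_i,b_{i-k})$, where $k<i\leq m$. Here $\epsilon=e_0$, and the matrix of the pairing is bidiagonal with ones on the diagonal. We take $R=Z$, and the product of the moduli is $|z|^{-m(m+1)/2}$.

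\medskip
In each case, the hypotheses of Lemma~\ref{lem:exchange} can be read off from the order which defines $\mathfrak d$. No index lies strictly between the two members of an exchanged pair. Moreover, if $j<l<j'$ and $\epsilon_{j'j}\neq0$, then both $(j,l)$ and $(l,j')$ are exchanged pairs.

Put $\nu(z)=\mu(z)|z|^{m(m+1)/2}$, and define
\begin{align*}
J_i(\varphi)&=\int_{[H]}\F_i(h\varphi)\,\nu(\det h)|\det h|^{1-m}\,dh\qquad(i=0,1),\\
J_2(\varphi)&=\int_{[H]}\F_2(h\varphi)\,\nu(\det h)\,dh,\\
J_3(\varphi)&=\int_{[Z]}\F_3(z\varphi)\,\nu(z)\,dz.
\end{align*}

\begin{lemma}\label{lem:conv}
These integrals converge absolutely, and $h'\mapsto J_0(h'\varphi)$ is a bounded continuous function on $[H']$.
\end{lemma}

\begin{proof}
Let $h$ lie in a Siegel set of $H(\A)$, with diagonal part $(r_1,r_2)$. Put $\eta=|r_1/r_2|^{1/2}\gg1$ and $D=|\det h|$. We apply (\ref{eqn:decay}) three times.

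For $U_2$ and $U_3$, take the order $x<a_1<b_1<\dots<a_m<b_m<y$ and $j=1,2,n-1$. For every $A$, this gives
\begin{equation}\label{eqn:decay3}
\varphi(uh)\ll_A\left(\eta\max(D,D^{-1})\right)^{-A}\qquad(u\in U_3(\A)).
\end{equation}

For $U_0$, take the order $a_1<b_1<\dots<b_m<x<y$ and $j=1$. This gives $\F_0(hh'\varphi)\ll_A(\eta D^{1/n})^{-A}$, uniformly in $h'\in H'(\A)$, which suffices for $D\geq1$.

For $D\leq1$, we pass to $U_0^-$ by chain (b), and take the order $x<y<a_1<b_1<\dots<b_m$ and $j=n-1$. This gives $\F_0(hh'\varphi)\ll_A D^{2m-2}(\eta D^{-1/n})^{-A}$, again uniformly in $h'$.

Finally, $\F_1$ is an average of $H'(\A)$-translates of $\F_0$.
\end{proof}

\subsection{Unfolding}

\begin{lemma}\label{lem:unfold}
The matrix $\xi^1_T$ is null for $J_2$ if and only if $\xi^2_T$ is null for $J_3$.
\end{lemma}

\begin{proof}
We have $U_3=U_2X$, where $X\cong\mathbb G_a^4$ consists of the entries $(x,V_1)$ and $(V_m,y)$. For a row $\beta$ and a column $\gamma$ in $F^2$, let $\F_{\beta,\gamma}$ be the Fourier coefficient along $U_3$ for the character
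\[u\mapsto\psi\left(\tr e(u-1)+u_{xV_1}\gamma+\beta u_{V_my}\right).\]
Then $\F_2=\sum_{\beta,\gamma}\F_{\beta,\gamma}$. The sum and the integral defining $J_2$ converge absolutely together. Indeed, for $h$ in a Siegel set the pairs $(\beta,\gamma)$ which contribute lie in a fixed lattice, and integration by parts along $X$ costs only a fixed power of $\eta\max(D,D^{-1})$ in (\ref{eqn:decay3}). By automorphy,
\begin{equation}\label{eqn:rational}
\F_{\beta,\gamma}(h\varphi)=\F_{\beta h,h^{-1}\gamma}(\varphi)\quad(h\in H(F)),\qquad
\F_{\beta_0,q\gamma_0}(\varphi)=\F_3(\iota(q)\varphi)\quad(q\in F^\times).
\end{equation}

For $h\in H(\A)$, the linear form $\varphi\mapsto\F_{\beta,\gamma}(h\varphi)$ transforms under $X(\A)$ by the character attached to $(\beta h,h^{-1}\gamma)$. Let $\varphi\in\pi_v[\xi_T^1]\otimes\pi^v$. Comparing characters of $X(\p^N)$, we see that $\F_{\beta,\gamma}(h\varphi)=0$ unless
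\begin{equation}\label{eqn:support}
\beta h_v\equiv\beta_0,\qquad h_v^{-1}\gamma\equiv q_0\gamma_0\pmod{\p^N}.
\end{equation}
In particular, $q=\beta\gamma$ is congruent to the unit $q_0$, and so $q\neq0$. The pairs with $\beta\gamma=q$ form a single $H(F)$-orbit, and the stabilizer of $(\beta_0,q\gamma_0)$ is $Z(F)$. Write $H=Z\ltimes H_1$, where $H_1=\SL_2$. Unfolding by means of (\ref{eqn:rational}), we obtain
\begin{equation}\label{eqn:level}
J_2(\varphi)=\sum_{\substack{q\in F^\times\\q\equiv q_0\bmod\p^N}}\ \int_{H_1(\A)}J_3(\iota(q)h\varphi)\,dh.
\end{equation}

For $h\in H_1$, the entries of $\beta_0h$ and $h^{-1}\gamma_0$ are, up to sign, the four entries of $h$. So (\ref{eqn:support}) shows that the integrand in (\ref{eqn:level}) vanishes unless $h_v\in K$. Such an $h_v$ fixes $\varphi$, because $A_1=0$. Also, $\iota(q)$ maps $\pi_v[\xi^1_T]$ onto $\pi_v[\xi_T^2]$. Hence, if $\xi^2_T$ is null for $J_3$, every term of (\ref{eqn:level}) vanishes.

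Conversely, suppose that $\xi_T^1$ is null for $J_2$. Fix $q\in F^\times$ with $q\equiv q_0\bmod\p^N$. Let $f\geq0$ be a smooth function on $(\A^v)^4$ which is positive at $(\beta_0,q\gamma_0)$ and is supported in a small compact neighborhood of this point. Convolve $\varphi$ along $X(\A^v)$ with the inverse Fourier transform of $f$. This multiplies $\F_{\beta,\gamma}(h\varphi)$ by $f(\beta h^v,(h^v)^{-1}\gamma)$. Since $F$ is discrete in $\A$, only the chosen $q$ survives in (\ref{eqn:level}) once the support is small enough. Therefore
\[\int_{H_1(\A^v)}J_3(\iota(q)h\varphi)\,f(\beta_0h,qh^{-1}\gamma_0)\,dh=0.\]
The map $h\mapsto(\beta_0h,qh^{-1}\gamma_0)$ is a closed embedding. Shrinking the support of $f$ thus gives $J_3(\iota(q)\varphi)=0$. So $\xi_T^2$ is null for $J_3$.
\end{proof}

\begin{prop}\label{prop:transfer}
The matrix $\xi_T$ is null for $M$ if and only if $\xi^0_T$ is null for $J_1$.
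\end{prop}

\begin{proof}
By (\ref{eqn:xi}), the matrix $\xi^0_T$ is adapted to every group in chain (a). By Lemma~\ref{lem:exchange}, it is null for $J_1$ if and only if it is null for $J_2$. Since $J_2$ transforms by a character under $H(\A)$, we may replace $\xi^0_T$ by $\xi^1_T$. Lemma~\ref{lem:unfold} then passes to $\xi^2_T$ and $J_3$. Since $J_3$ transforms by a character under $U_3(\A)$, which contains $u_T$, we may replace $\xi_T^2$ by $\xi_T$. By (i) and (ii), the matrix $\xi_T$ is adapted to every group in chain (c). So Lemma~\ref{lem:exchange} passes from $J_3$ to $M$.
\end{proof}

\subsection{Poisson Summation}
Let $N'\subset H'$ be the upper unipotent subgroup, so that $U_1=U_0N'$. Then $J_1(h'\varphi)$ is the constant term of the bounded automorphic function $J_0(h'\varphi)$. Let $\Phi$ be a Schwartz-Bruhat function on $\A^2$, and put
\[\widehat\Phi(r_1,r_2)=\int_{\A^2}\Phi(r_1',r_2')\,\psi(r_1'r_2-r_2'r_1)\,dr'.\]
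Poisson summation gives $\sum_{r\in F^2}\Phi(rh')=\sum_{r\in F^2}\widehat\Phi(rh')$ for $h'\in H'(\A)$. These sums are integrable over $[H']$, even with absolute values inside. Suppose that $\Phi(0)=\widehat\Phi(0)=0$. Integrating against $J_0(h'\varphi)$ and unfolding, we get
\begin{equation}\label{eqn:poisson}
\int_{N'(\A)\backslash H'(\A)}J_1(h'\varphi)\,\Phi((0,1)h')\,dh'
=\int_{N'(\A)\backslash H'(\A)}J_1(h'\varphi)\,\widehat\Phi((0,1)h')\,dh',
\end{equation}
and both sides converge absolutely.

Now suppose that $\xi_{T^*}$ is null for $M$. By Proposition~\ref{prop:transfer}, the matrix $\xi^0_{T^*}$ is null for $J_1$. Let $\varphi\in\pi_v[\xi^0_T]\otimes\pi^v$. Take $\Phi=\Phi_v\otimes\Phi^v$, where $\Phi^v$ is arbitrary and
\[\Phi_v(r_1,r_2)=\mathbf 1_{\p^N}(r_1)\,\mathbf 1_{1+\p^N}(r_2)\,\psi_v\left(2\delta(r_2-1)\right).\]
Then $\widehat\Phi_v$ is supported on $(2\delta,0)+(\p^N)^2$. In particular, both functions vanish at $0$.

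On the right side of (\ref{eqn:poisson}), we must have $h'_v\in N'(F_v)\,\sigma\,(K\cap H'(F_v))$. The conjugate of $\xi^0_T$ by $\sigma\in H'(\ro)$ is $H(\ro)$-conjugate to $\xi^0_{T^*}$, so it is null for $J_1$. Hence the right side is zero.

On the left side, we must have $h'_v\in N'(F_v)k$ with $k\in K\cap H'(F_v)$. Since $k_{11}-1\equiv1-k_{22}$ modulo $\p^{2N}$, we have
\[k\varphi=\psi_v\left(\tr d(k-1)\right)\varphi=\psi_v\left(-2\delta(k_{22}-1)\right)\varphi.\]
This cancels the phase of $\Phi_v$. It follows that
\[\int_{N'(\A^v)\backslash H'(\A^v)}J_1(h'\varphi)\,\Phi^v((0,1)h')\,dh'=0\]
for every $\Phi^v$. Thus the measure $J_1(h'\varphi)\,dh'$ has zero push-forward under the continuous injection $h'\mapsto(0,1)h'$ into $(\A^v)^2$. The measure is therefore zero. Its density is continuous, so $J_1(\varphi)=0$.

We have shown that $\xi_T^0$ is null for $J_1$. By Proposition~\ref{prop:transfer}, the matrix $\xi_T$ is null for $M$, which is the first statement of Lemma~\ref{lem:main}.

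\section{Contribution of the Cusp Forms}\label{sec:cusp}

Let $\zeta\in M_m(\ro)$ have irreducible characteristic polynomial modulo $\p$. Let $\phi$ be a $\chi_\zeta$-eigenvector of $K_m$ in a smooth representation of $\GL_m(F_v)$. Let $Q$ be a proper standard parabolic subgroup with unipotent radical $U_Q$, and let $\ell$ be a $U_Q(F_v)$-invariant linear form. We claim that
\begin{equation}\label{eqn:elliptic}
\ell(g\phi)=0\qquad\text{for all }g\in\GL_m(F_v).
\end{equation}
The $Q(F_v)$-translates of $\ell$ are again invariant, so we may assume that $g\in\GL_m(\ro)$. Then $g\phi$ is an eigenvector for $\chi_{g\zeta g^{-1}}$. If $\ell(g\phi)\neq0$, this character is trivial on $U_Q(\p^N)$. This means that $g\zeta g^{-1}$ is block upper triangular modulo $\p^N$, which contradicts irreducibility.

Now suppose that $P_T$ is irreducible modulo $\p$, and that $M(\varphi)\neq0$ for some $\varphi\in\pi_v[\xi_T]\otimes\pi^v$. Then $\Theta_\varphi$ is non-zero, and it is a $\chi_{\zeta_T}$-eigenfunction of $K_m$. By (ii) and (\ref{eqn:elliptic}), all its constant terms vanish. Hence the integral (\ref{eqn:pairing}) is non-zero for some $f$ in a cuspidal representation $\tau$ with central character $\omega$. By (\ref{eqn:criterion}), we have $\Lambda(s,\pi\times\tau)\neq0$.

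Averaging $f$ over $K_m$ shows that $\tau_v[-\zeta_T]\neq0$. Since $\tau_v$ is irreducible, (\ref{eqn:elliptic}) shows that all its proper Jacquet modules vanish. So $\tau_v$ is supercuspidal, and the second statement of Lemma~\ref{lem:main} follows.

\section{Contribution of the Eisenstein Series}\label{sec:eis}

In this section, $P_T$ has $m$ distinct non-zero roots modulo $\p$. By Hensel's lemma, $P_T=\prod_i(t-\alpha_i)$, where the $\alpha_i\in\ro^\times$ are distinct modulo $\p$ and have sum zero.

Two Hessenberg matrices in $M_k(\ro)$ with the same characteristic polynomial are conjugate under $N_k(\ro)$. Indeed, each becomes a companion matrix in the basis obtained by applying its powers to the first standard vector.

\subsection{Two Local Computations}

\begin{lemma}\label{lem:localpi}
There are $h_0\in\GL_m(\ro)$ and $\varphi_v\in\pi_v[\xi_T]$ with the following properties. The matrix $h_0\zeta_Th_0^{-1}$ is Hessenberg. The $\psi_v$-Whittaker function of $\varphi_v$, restricted to $\GL_m(F_v)$, is supported on $N_m(F_v)h_0K_m$ and is non-zero at $h_0$.
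\end{lemma}

\begin{proof}
We have
\[t^n=\det T=(t-\delta)P_TT_{22}-T_{21}(T_{12}-\lambda T_{22}).\]
As $P_T(0)$ is a unit, $t$ is a unit of $\ro[t]/(P_T)$, and hence so is $T_{21}$. By (iii), the matrix $h_0$ with rows $\rho_T\zeta_T^{m-1},\dots,\rho_T\zeta_T,\rho_T$ lies in $\GL_m(\ro)$. Together with (i), this shows that $\xi'=h_0\xi_Th_0^{-1}$ is Hessenberg. Its characteristic polynomial is $t^n$, so it is $N_n(\ro)$-conjugate to $\epsilon=\sum_jE_{j+1,j}$.

Write $\psi_v(r)=\psi_0(\kappa r)$, where $|\kappa|_v>1$, and put $g_0=\diag(\kappa^{n-1},\dots,\kappa,1)$. Then $W_1(g)=W_0(g_0gg_0^{-1})$ is a $\psi_v$-Whittaker function of $\pi_v$ with $W_1(1)=1$. It is fixed by the lower triangular elements of $K$. By the Iwahori factorization of $K$, it agrees with $\chi_\epsilon$ on $K$. So its projection to $\pi_v[\epsilon]$ is non-zero at $1$. Translating by $N_n(\ro)$, we obtain $W\in\pi_v[\xi']$ with $W(1)\neq0$.

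Let $k\leq m$, and suppose that $W(g)\neq0$ with $g\in\GL_k(F_v)$. Take $u=1+\sum_{i\leq k}u_iE_{i,k+1}$ with $u_i\in\p^N$. Computing $W(gu)$ in two ways gives
\[\psi_v\Big(\sum_ig_{ki}u_i\Big)=\psi_v(u_k).\]
So the last row of $g$ is congruent to $(0,\dots,0,1)$ modulo $\p^N$. Therefore $g$ lies in $N_k(F_v)\GL_{k-1}(F_v)(K\cap\GL_k(F_v))$. By induction, the restriction of $W$ to $\GL_m(F_v)$ is supported on $N_m(F_v)K_m$. We take $\varphi_v=h_0^{-1}W$.
\end{proof}

\begin{lemma}\label{lem:localps}
Let $\Pi_v$ be induced from unitary characters $\chi_1,\dots,\chi_m$ of $F_v^\times$ such that $\chi_i(1+r)=\psi_v(\alpha_ir)$ for $r\in\p^N$. Let $\zeta\in M_m(\ro)$ be Hessenberg with characteristic polynomial $P_T$. Then $\Pi_v[\zeta]$ is one-dimensional, and the $\psi_v$-Whittaker functional is non-zero on it.
\end{lemma}

\begin{proof}
Let $B$ be the upper triangular subgroup of $\GL_m(F_v)$, and let $g\in\GL_m(\ro)$. Compare the two characters of $B\cap K_m$ which arise from left and right equivariance. This shows that $BgK_m$ supports a $\chi_\zeta$-eigenvector exactly when $g\zeta g^{-1}$ is upper triangular modulo $\p^N$ with diagonal $(\alpha_1,\dots,\alpha_m)$. As the $\alpha_i$ are distinct modulo $\p$, at most one double coset has this property.

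Choose $u_0\in N_m(\ro)$ such that $u_0\zeta u_0^{-1}$ is the lower bidiagonal Hessenberg matrix with diagonal $(\alpha_m,\dots,\alpha_1)$. If $w_0$ is the long Weyl element, then $g=w_0u_0$ has the property. So $\Pi_v[\zeta]$ is spanned by a function $\phi$ supported on
\[Bw_0u_0K_m=Bw_0N_m(\p^N)u_0.\]
For $u\in N_m(\p^N)$, we have $\phi(w_0uu_0)=\psi_v(\sum_iu_{i,i+1})\,\phi(w_0u_0)$. Thus the integrand of the Jacquet integral of $\phi$ is a non-zero constant on its support.
\end{proof}

\subsection{Separating the Spectrum}
The compact group $1+\p^N$ embeds in the id\`ele class group. So there are unitary Hecke characters $\chi_1,\dots,\chi_{m-1}$ whose components at $v$ are as in Lemma~\ref{lem:localps}. Define $\chi_m$ by $\chi_1\cdots\chi_m=\omega^{-1}$. It satisfies the same condition, since $\sum\alpha_i=0$ and $\omega_v$ is trivial on $1+\p^N$.

For $\theta\in\R^m$ with $\sum\theta_i=0$, let $\Pi(\theta)$ be the representation induced from the characters $\chi_j|\cdot|^{i\theta_j}$. It is irreducible. Let $E(\phi,\theta)$ be the Eisenstein series attached to $\phi\in\Pi(\theta)$. Let $S$ be a finite set of places which contains $v$, the archimedean places, and all places where $\pi$, $\psi$, or some $\chi_j$ is ramified.

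Each $L^S(\,\cdot\,,\pi\otimes\overline{\chi}_j)$ is entire and not identically zero. Since $m\geq2$, no coordinate $\theta_j$ is constant on the hyperplane $\sum\theta_i=0$. So we may fix a point $\theta^0$ of this hyperplane with
\begin{equation}\label{eqn:product}
\prod_{j=1}^mL^S(s-i\theta^0_j,\pi\otimes\overline{\chi}_j)\neq0.
\end{equation}

For $j\neq k$, the character $\chi_j/\chi_k$ is ramified at $v$, so its $L$-function is finite and non-zero on the line $\Re(s)=1$. Hence $\phi\mapsto\W(E(\phi,\theta^0))$ is a non-zero multiple of the product of the local Whittaker functionals \cite[Chapter~7]{Sha}.

We choose pure tensors $\varphi\in\pi$ and $\phi_1,\phi_2\in\Pi(\theta^0)$ as follows, with $\phi_1$ and $\phi_2$ finite under the standard maximal compact subgroup.
\begin{itemize}
\item Outside $S$, all three are spherical.
\item At $v$, we take $\varphi_v$ from Lemma~\ref{lem:localpi}, and we let $\phi_{1,v}=\phi_{2,v}$ be a unit vector in $\Pi_v(\theta^0)[\zeta_T]$.
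\item At $w\in S\setminus\{v\}$, we take $\phi_{2,w}$ outside the kernel of the Whittaker functional, and any $\phi_{1,w}\neq0$. Using the Kirillov model, we choose $\varphi_w$ so that its Whittaker function has compact support on $N_m(F_w)\backslash\GL_m(F_w)$ and its local integral against $\overline{W_{\phi_{1,w}}}$ is non-zero at $s$.
\end{itemize}

By Lemma~\ref{lem:localps} for $\zeta_T$, we have $\W(E(\phi_2,\theta^0))\neq0$. Next, apply (\ref{eqn:RS}) to $f=\overline{E(\phi_1,\theta^0)}$. The local integrals at the places in $S$ are entire. The one at $v$ is a positive multiple of $W_{\varphi_v}(h_0)\overline{W_{\phi_{1,v}}(h_0)}$. This is non-zero by Lemma~\ref{lem:localpi} and by Lemma~\ref{lem:localps} for $h_0\zeta_Th_0^{-1}$. The places outside $S$ give (\ref{eqn:product}), by analytic continuation. In view of (\ref{eqn:pairing}), we conclude that
\begin{equation}\label{eqn:nonzero}
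\langle\Theta_\varphi,E(\phi_1,\theta^0)\rangle\,\W(E(\phi_2,\theta^0))\neq0.
\end{equation}

Choose $f=\otimes f_w\in C_c^\infty(\GL_m(\A))$, finite on both sides under the maximal compact subgroup, which acts on $\Pi(\theta^0)$ by $\phi\mapsto\langle\phi,\phi_1\rangle\phi_2$. We take $f_w$ to be the unit of the spherical Hecke algebra for $w\notin S$, and $f_v$ to be the projector onto the $\chi_{\zeta_T}$-eigenspace of $K_m$. At the remaining places, $f_w$ exists by irreducibility and admissibility. Write $R$ for the right regular representation. Since $[N_m]$ is compact, there is a Poincar\'e series $\mathcal P$, compactly supported modulo $Z(\A)\GL_m(F)$, such that
\[\W(R(f)\Theta)=\langle\Theta,\mathcal P\rangle\]
for every continuous automorphic function $\Theta$ with central character $\omega^{-1}$.

Suppose now that $\xi_T$ is null for $M$. Let $\mathcal T$ lie in the spherical Hecke algebra of $\GL_m$ outside $S$. Then $R(f)\mathcal T\Theta_\varphi=\Theta_{\varphi'}$ for some $\varphi'\in\varphi_v\otimes\pi^v$, and so
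\[\langle\mathcal T\Theta_\varphi,\mathcal P\rangle=M(\varphi')=0.\]
The operators $\mathcal T$ form a commutative algebra of bounded operators on $L^2$ which is closed under adjoints. By the Stone-Weierstrass theorem, the spectral measure of the pair $(\Theta_\varphi,\mathcal P)$ for this algebra is zero.

On the other hand, this measure is computed by the spectral decomposition of Langlands \cite{MW3}. By the description of the discrete spectrum \cite{MW2} and the classification theorem of Jacquet and Shalika \cite{JS}, the Hecke eigenvalues outside $S$ determine the inducing datum up to permutation. The $\chi_j$ have distinct restrictions to $1+\p^N$. So the family $\Pi(\theta)$ injects into the set of systems of eigenvalues, and no other part of the spectrum meets its image. On this family, the measure is a positive multiple of $\mathcal D(\theta)\,d\theta$, where
\[\mathcal D(\theta)=\sum_\phi\langle\Theta_\varphi,E(\phi,\theta)\rangle\,\W\left(R(f)E(\phi,\theta)\right).\]
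Here $\phi$ runs over an orthonormal basis of the finitely many types that $f$ sees. The function $\mathcal D$ is continuous, so it vanishes identically. But $\mathcal D(\theta^0)$ is the number in (\ref{eqn:nonzero}). This contradiction proves the third statement of Lemma~\ref{lem:main}.

\section{Construction of $T$}\label{sec:T}

It remains to prove Proposition~\ref{prop:T}. We may discard finitely many places $v$, and in particular we assume that $v\nmid2$.

\subsection{The Case $m\geq3$}
Choose a rational prime $p\nmid m(m-1)$ which is unramified in $F$, and put
\[Q=t^m-p,\qquad P=t^m+t-p.\]
Let $L$ be the splitting field of $(t^m-1)P$ over $F$. Both factors are separable modulo $p$, so $L$ is unramified above $p$. Thus $Q$ is an Eisenstein polynomial over $L$, and $L(p^{1/m})/L$ is cyclic of degree $m$. Apply Chebotarev's theorem to a generator of its Galois group, viewed in ${\rm Gal}(L(p^{1/m})/F)$. We obtain a set of places $v$ of positive density at which $P$ has $m$ distinct non-zero roots in $\ro/\p$ and $Q$ is irreducible modulo $\p$. So it suffices to find, for almost all $v$, an admissible $T$ with $P_T=P$ and $P_{T^*}=Q$.

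Let $B$ and $C$ be polynomials of degree less than $m$, let $\delta$ and $\kappa$ be scalars, and consider
\[T=\begin{bmatrix}(t-\delta)P+B&(1-\kappa)C\\B&(t+\delta)Q+C\end{bmatrix}.\]
Neither $P$ nor $Q$ has a term in $t^{m-1}$, so $T$ has the required leading terms. The condition $\det T=t^n$ reads
\begin{equation}\label{eqn:curve}
(t^2-\delta^2)PQ+(t-\delta)PC+(t+\delta)QB+\kappa BC-t^{2m+2}=0.
\end{equation}
Suppose that (\ref{eqn:curve}) holds over $\ro$ and that
\[G=\delta\,(1-\kappa)\,B(\delta)\,C(-\delta)\]
is a unit. Then $T$ is admissible, and the definitions give $P_T=P$ and $P_{T^*}=Q$.

The left side of (\ref{eqn:curve}) has degree at most $2m$ in $t$. So (\ref{eqn:curve}) is a system of $2m+1$ equations in the $2m+2$ unknowns $(B,C,\kappa,\delta)$. It has the rational solution
\[\delta=\kappa=0,\qquad B=-(t-p)^2,\qquad C=p^2,\]
because $tPQ+p^2P-(t-p)^2Q=t(Q+p)^2=t^{2m+1}$. At this point, the derivative with respect to $(B,C,\kappa)$ is
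\[(\dot B,\dot C,\dot\kappa)\mapsto t(P\dot C+Q\dot B)+\dot\kappa BC.\]
This is a bijection onto the polynomials of degree at most $2m$, since $P$ and $Q$ are coprime and $B(0)C(0)\neq0$. So the solution is a smooth point of a curve, and $\delta$ is a local parameter there. The component through a smooth rational point is geometrically irreducible. The function $G$ is not identically zero on this component, because $G/\delta$ is non-zero at our point.

The smooth points of this component at which $G\neq0$ therefore form a geometrically irreducible curve over $\Q$. By the Weil bound and Hensel's lemma, for almost all $v$ it has a point with coordinates in $\ro$ at which $G$ is a unit. This gives the required $T$.

\subsection{The Case $m=2$}
For $u\in\ro$, put
\begin{align*}
T_{11}&=t^3-t^2+(1+u)t+\tfrac12(u^2-u-1),&T_{12}&=1,\\
T_{22}&=t^3+t^2-ut-\tfrac12(u^2+3u+1),&T_{21}&=T_{11}T_{22}-t^6.
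\end{align*}
Then $\delta=1$ and $\det T=t^6$. Expanding the product shows that $\deg T_{21}\leq1$ and that $T_{21}(1)=-\frac14G(u)$, where
\[G(u)=u^4+6u^3+3u^2+2u+1.\]
If $G(u)$ is a unit, then $T$ is admissible, and
\[P_T=t^2-\frac{u(u^2-u-1)^2}{G(u)},\qquad P_{T^*}=t^2-u.\]
None of the polynomials $u$, $G(u)$, and $uG(u)$ is a square in $\overline{\Q}[u]$. By the Weil bound for character sums, for almost all $v$ there is a $u$ such that $u$ and $G(u)$ are both non-squares modulo $\p$ and $u^2-u-1$ is a unit. For this $u$, the polynomial $P_T$ has two distinct non-zero roots modulo $\p$, and $P_{T^*}$ is irreducible modulo $\p$. This completes the proof of Proposition~\ref{prop:T}.

\end{document}
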